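\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[algo2e,ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\Ram}{\mathsf{Ram}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\bw}{\mathsf{bw}}
\newcommand{\rk}{\mathsf{rank}}
\newcommand{\calA}{\mathcal{A}}
\DeclareMathOperator{\Exp}{\mathbb{E}}

\begin{document}

\title{Hardness of Ramsey's Theorem for Cutting Planes\\ via Multiparty Bottleneck Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the length of cutting planes proofs of upper bounds on Ramsey numbers. We show that proving $R(k)\le 4^k$ requires length $2^{2^{\Omega(k)}}$, even in semantic cutting planes with arbitrary coefficients. This is optimal up to the constant in the top exponent, and it remains true when $4$ is replaced by any larger constant. For large constants, we also show that no argument based on splitting the variables between two parties can give such a bound.
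\end{abstract}

\tableofcontents

\section{Introduction}

Ramsey's theorem states that every red--blue colouring of the edges of a large enough complete graph contains a monochromatic $k$-clique. The least number of vertices for which this holds is the \emph{Ramsey number} $R(k)$. The classical bounds are $2^{k/2}\le R(k)\le 4^k$~\cite{Erd47,ES35}, and it took almost ninety years to lower the base of the upper bound~\cite{CGMS23}.

A lower bound on $R(k)$ is witnessed by a single colouring. An upper bound has to exclude all colourings, which amounts to showing that a certain $0/1$ integer program has no solution. We ask how long such an argument must be if it uses the standard reasoning of integer programming.

\subsection{Ramsey's Theorem in Proof Complexity}

The formula $\Ram(n,k)$ has one variable for each edge of $K_n$ and says that no $k$-clique is monochromatic. A refutation of it is a proof that $R(k)\le n$. Krishnamurthy and Moll~\cite{KM81} proposed these formulas as candidate hard instances in 1981. For the critical value $n=R(k)$, Kraj\'i\v{c}ek~\cite{Kra11} showed that they are hard for bounded-depth Frege. For $n=4^k$, Pudl\'ak gave bounded-depth Frege refutations of quasipolynomial size~\cite{Pud91}, and later proved that resolution needs length $2^{n^{1/4-o(1)}}$~\cite{Pud12}.

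Less is known about \emph{cutting planes}~\cite{CCT87}, which simulates resolution and can also count. Lauria~\cite{Lau16} proved that refutations of $\Ram(4^k,k)$ have rank $2^{\Omega(k)}$. A rank bound says nothing about the length of dag-like proofs, and to our knowledge no superpolynomial length bound was known.

One reason is that the published length lower bounds for dag-like cutting planes that we know of all split the variables between two parties. This is true of interpolation~\cite{Pud97}, of its extensions to random formulas~\cite{HP17,FPPR22}, and of lifting~\cite{GGKS20}. It is also true of \emph{bottleneck counting}, which Sokolov~\cite{Sok24} applied to random formulas, Beame and Whitmeyer~\cite{BW25} to the binary pigeonhole principle, and de Rezende, Engstr\"om, Ghannane, Janett and Riazanov~\cite{dREGJR26} to binary-encoded clique formulas. As we explain below, two parties are not enough for Ramsey formulas.

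The formulas studied here should not be confused with the \emph{Ramsey principles} of~\cite{LPRT17}, which are the subject of a question in~\cite{dREGJR26}. There the graph is fixed and the variables name a homogeneous set in it. Here the variables describe the graph.

\subsection{Our contributions}

Our main result is that Ramsey's theorem is exponentially hard for cutting planes.

\begin{theorem}[Informal]\label{thm:informal}
For $n=4^k$, semantic cutting planes refutations of $\Ram(n,k)$ have length $2^{2^{\Omega(k)}}=2^{n^{\Omega(1)}}$. The same holds for $n=C^k$, for every constant $C$.
\end{theorem}

The formula itself has size $2^{O(k^2)}$. The Erd\H{o}s--Szekeres proof is a decision tree of depth at most $2\cdot4^k$, so there is a refutation of length $2^{O(4^k)}$. Thus the shortest refutation of $\Ram(4^k,k)$ has length $2^{2^{\Theta(k)}}$. The theorem also covers the critical formulas of Krishnamurthy and Moll, and our bound stays superpolynomial for $n$ as large as $k^{k/6}$.

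Our second result is a simple observation that shows why a new method is needed. \emph{Triangle-DAGs} are the two-party protocols that underlie the lower bounds listed above.

\begin{theorem}[Informal]\label{thm:informal-two}
For $n=256^k$ and every division of the variables between two parties, a falsified clause of $\Ram(n,k)$ can be found by a triangle-DAG of size linear in the number of clauses.
\end{theorem}

Together, the two theorems give explicit formulas that are exponentially hard for cutting planes, although every two-party search problem obtained by splitting their variables is easy.

\subsection{Discussion}

The constant in our top exponent is very small. For $n=4^k$ we obtain length $2^{2^{k/65536-O(1)}}$, and we have not tried to optimize it. Some loss seems tied to the method, since each of $\ell$ parties holds only about a $1/\ell$ fraction of the edges of a typical clique. In particular, we do not improve on~\cite{Pud12} for resolution.

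\begin{problem}
Does cutting planes need length $2^{n^{1/4-o(1)}}$ to refute $\Ram(n,k)$ for $n=4^k$?
\end{problem}

The number of parties that we use grows like $n^{O(1/k)}$, so our bound disappears when $n$ is much larger than $k^k$. Adding vertices can only make the formula easier, and we do not know by how much.

\begin{problem}
Is there a lower bound of $2^{2^{\Omega(k)}}$ on cutting planes refutations of $\Ram(n,k)$ that holds for all $n$?
\end{problem}

\subsection{Techniques}

We start from the argument of~\cite{dREGJR26}, which builds on~\cite{Hak85,HC99,Sok24,BW25}.

\paragraph{Bottleneck counting.}
That argument visits the lines of a proof in order. It gives each input of each party a \emph{block width}, the number of blocks needed to locate a falsified clause whenever the line is false. An input is deleted as soon as its width exceeds a threshold. If the inputs of one party have small width, then few inputs of the other party have large width, so each line deletes little. On the other hand, many inputs must be deleted by the end. The formula enters only through a density property of a random object. We keep this plan, with the vertices of $K_n$ as blocks, and make two changes.

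\paragraph{Many parties.}
We distribute the edges at random among a large constant number of parties, so that no $k$-clique is concentrated on one of them. A linear inequality is still a sum of one term for each party. Tree-like proofs were studied with many parties in~\cite{BW25}. For dag-like proofs, we let each input carry a small set of vertices, and require that whenever a line is false, the sets of all parties \emph{together} contain something atypical. We then shrink the sets one party at a time. Since the line is a sum, the other parties have a single worst joint input, just as a triangle has a largest slice.

\paragraph{Overlapping clauses.}
The two-party arguments need every step towards a falsified clause to be unlikely. This fails for Ramsey formulas. If the vertices listed so far contain many red $(k-1)$-cliques, then a typical new vertex completes one of them. We therefore give a weight to every partially listed monochromatic subgraph, in the manner of the Erd\H{o}s--Selfridge potential~\cite{ES73}. We call the lists \emph{heavy} if some part of them has total weight larger than its size. A monochromatic $k$-clique is heavy, while one party is unlikely to turn light lists into heavy ones. The covering tree of~\cite{dREGJR26} becomes an induction in which branches are counted with these weights.

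\section{Preliminaries}

Logarithms are in base $2$, random variables are set in bold, and $[n]=\{1,\dots,n\}$. We assume throughout that $n\ge k\ge2$.

\subsection{Graph Theory}

Let $E$ be the edge set of the complete graph on $[n]$. A \emph{colouring} is a vector $x\in\{0,1\}^E$. We write $R_r(k)$ for the least $n$ such that every colouring of $E$ with $r$ colours has a monochromatic $k$-clique. Thus $R(k)=R_2(k)$. A standard bound is $R_r(k)\le r^{rk}$ for $r\ge2$~\cite{GRS90}.

An \emph{$\ell$-partition} is a map $\pi\colon E\to[\ell]$. We call $j\in[\ell]$ a \emph{party}. It holds the edges $E_j=\pi^{-1}(j)$, and its set of inputs is $X_j=\{0,1\}^{E_j}$. A colouring is then a tuple $x=(x_1,\dots,x_\ell)\in X_1\times\dots\times X_\ell$. For $Q\subseteq[n]$, let $E_j[Q]$ be the set of edges of $E_j$ with both endpoints in $Q$.

\subsection{Proof Complexity}

\paragraph{Cutting Planes.}
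A clause is represented by the inequality stating that its literals sum to at least $1$, where the literal $\overline z$ is read as $1-z$. A \emph{semantic cutting planes refutation} of a CNF formula is a sequence of linear inequalities with real coefficients that ends in $0\ge1$. Each inequality is a clause, a bound $z\ge0$ or $z\le1$, or a consequence over $0/1$ assignments of at most two earlier inequalities. The \emph{length} is the number of inequalities. Addition, multiplication by a positive scalar and rounded division are special cases of the inference rule.

\paragraph{Shape-DAGs.}
We use the top-down view of proofs from~\cite{Sok17,GGKS20}, with the following shapes. Fix a partition of the variables of a CNF formula $F$ among $\ell$ parties with input sets $X_1,\dots,X_\ell$. A \emph{sum shape} is a set
\[
T=\Bigl\{x\in X_1\times\dots\times X_\ell \;\Bigm|\; \textstyle\sum_{j=1}^{\ell}a_j(x_j)<b\Bigr\},
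\]
where $b\in\mathbb R$ and the functions $a_j\colon X_j\to\mathbb R$ are arbitrary. For $\ell=2$, sum shapes are exactly triangles.

\begin{definition}
A \emph{sum-DAG solving $\Search_F$} is a rooted directed acyclic graph of fan-out at most $2$ with a sum shape $T_u$ at each node $u$, such that:
\begin{enumerate}
\item the shape at the root contains every assignment;
\item the shape at an inner node is contained in the union of the shapes at its children;
\item each leaf $u$ has a clause of $F$ that is falsified by all assignments in $T_u$.
\end{enumerate}
Its \emph{size} is the number of nodes.
\end{definition}

\begin{proposition}\label{prop:cp-to-dag}
If $F$ has a semantic cutting planes refutation of length $L$, then for every partition of the variables there is a sum-DAG of size at most $L$ solving $\Search_F$.
\end{proposition}

\begin{proof}
Keep only the lines on which the last line depends, and make the premises of a line its children. Label each line by the set of $0/1$ assignments that violate it. Grouping the terms of the inequality by party shows that this set is a sum shape. Every assignment violates $0\ge1$, and an assignment that violates a conclusion violates one of its premises. Each leaf is labelled either by the assignments falsifying a clause or by the empty set.
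\end{proof}

\subsection{Encoding of the Ramsey Formula}

The formula $\Ram(n,k)$ has a variable $z_e$ for each $e\in E$. For every $k$-set $S\subseteq[n]$ it contains the two clauses
\[
\bigvee_{e\subseteq S}z_e\qquad\text{and}\qquad\bigvee_{e\subseteq S}\overline{z_e}\,.
\]
A colouring falsifies one of them exactly when $S$ is monochromatic. Hence the formula is unsatisfiable if and only if $n\ge R(k)$.

\section{Density Properties of Random Partitions}

Our lower bound holds for every partition in which no clique is concentrated on few parties. We need this even if each vertex may name its own favourite party.

\begin{definition}\label{def:scattered}
Let $\pi$ be an $\ell$-partition and let $p\colon[n]\to[\ell]$. An edge $uv$ is \emph{$p$-foreign} if $\pi(uv)\notin\{p(u),p(v)\}$. We say that $\pi$ is \emph{$k$-scattered} if, for every $p$, every $k$-set of vertices spans at least $\frac12\binom k2$ edges that are $p$-foreign.
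\end{definition}

A random partition has this property once the number of parties is large enough.

\begin{lemma}\label{lem:scattered}
Let $c\ge1$ be an integer, and let $n\le2^{ck}$, $\ell=2^{4c+4}$ and $k\ge20c+21$. A uniformly random $\ell$-partition is $k$-scattered with probability at least $1-2^{-k}$.
\end{lemma}

\begin{proof}
Write $K=\binom k2$. Fix a $k$-set $S$ and the values of $p$ on $S$. Each edge in $S$ fails to be $p$-foreign with probability at most $2/\ell$, independently of the others. By a union bound over sets of edges, more than $K/2$ of them fail with probability at most $2^K(2/\ell)^{K/2}=(8/\ell)^{K/2}$.

There are at most $(n\ell)^k$ choices of $S$ and of $p$ on $S$. So the partition is not $k$-scattered with probability at most
\[
\Bigl(n\ell\,(8/\ell)^{(k-1)/4}\Bigr)^k\le\Bigl(2^{\,5c+4-(k-1)/4}\Bigr)^k\le2^{-k}.\qedhere
\]
\end{proof}

\section{Lower Bound for Cutting Planes}

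The precise form of our main result is as follows. For $\ell\ge2$, define
\begin{equation}\label{eq:parameters}
\lambda=2^{(k-1)/(8\ell)}\qquad\text{and}\qquad q=\Bigl\lfloor\frac{\sqrt\lambda}{8\ell}\Bigr\rfloor .
\end{equation}

\begin{theorem}\label{thm:cp}
Let $c\ge1$ be an integer, let $n\le2^{ck}$ and $\ell=2^{4c+4}$, and let $q$ be given by \eqref{eq:parameters}. If $q\ge k$, then every semantic cutting planes refutation of $\Ram(n,k)$ has length at least $4^q$.
\end{theorem}

For constant $c$ we have $q=2^{\Omega(k)}$, which gives Theorem~\ref{thm:informal}. The case $n=4^k$ is $c=2$ and $\ell=4096$. For $c=\lfloor(\log k)/5\rfloor$ we have $\ell\le16k^{4/5}$, and so $q=2^{\Omega(k^{1/5})}$. For large $k$, this gives length $2^{2^{\Omega(k^{1/5})}}$ for all $n\le k^{k/6}$, where the formula has size $2^{O(k^2\log k)}$.

We derive Theorem~\ref{thm:cp} from a lower bound on sum-DAGs that holds for any scattered partition.

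\begin{theorem}\label{thm:dag}
Let $\ell\ge2$, let $\pi$ be a $k$-scattered $\ell$-partition, and let $q$ be given by \eqref{eq:parameters}. If $q\ge k$, then every sum-DAG solving $\Search_{\Ram(n,k)}$ with respect to $\pi$ has size at least $4^q$.
\end{theorem}

Indeed, in the setting of Theorem~\ref{thm:cp}, the assumption $q\ge k$ forces $\sqrt\lambda\ge2$. Hence $k-1\ge16\ell\ge20c+20$. Lemma~\ref{lem:scattered} then supplies a $k$-scattered partition, and Proposition~\ref{prop:cp-to-dag} turns a refutation into a sum-DAG for it.

From now on we fix $\pi$, $\lambda$ and $q$ as in Theorem~\ref{thm:dag}. Note that $\lambda\ge64q^2\ell^2$. We begin with some notation.

\paragraph{Pins and weights.}
A \emph{pin} is a pair $(v,j)\in[n]\times[\ell]$, meaning that party $j$ has listed the vertex $v$. A set $A$ of pins reveals the edges
\[
E(A)=\{uv\in E\mid(u,\pi(uv))\in A\text{ and }(v,\pi(uv))\in A\}.
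\]
We call $A$ a \emph{pattern} if no vertex occurs in exactly one pin of $A$. Its \emph{rank} is
\[
\rk(A)=\min_{p\colon[n]\to[\ell]}\bigl|\{e\in E(A)\mid e\text{ is $p$-foreign}\}\bigr| .
\]
The \emph{weight} of a pattern $A$ under a colouring $x$ is
\[
w_x(A)=2^{\rk(A)}\,\lambda^{-|A|}\cdot\bigl|\{\gamma\in\{0,1\}\mid x\text{ gives colour $\gamma$ to every edge of }E(A)\}\bigr| .
\]
The empty set is a pattern of weight $2$. For a set $Z$ of pins, let $W_x(Z)$ be the total weight of the nonempty patterns contained in $Z$.

\begin{definition}
A set $P$ of pins is \emph{light} under $x$ if $W_x(Z)\le|Z|$ for every $Z\subseteq P$. Otherwise it is \emph{heavy} under $x$.
\end{definition}

The empty set is light, and every superset of a heavy set is heavy. Whether $P$ is light depends only on the colours of $E(P)$. The next claim is the only place where we use that $\pi$ is scattered.

\begin{claim}\label{claim:clique-heavy}
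If the $k$-set $S$ is monochromatic under $x$, then $S\times[\ell]$ is heavy under $x$.
\end{claim}

\begin{proof}
The set $A=S\times[\ell]$ is a pattern, and $E(A)$ consists of all edges in $S$. Hence $\rk(A)\ge k(k-1)/4$. Since $\lambda^{k\ell}=2^{k(k-1)/8}$, we get
\[
W_x(A)\ge w_x(A)\ge2^{k(k-1)/4}\lambda^{-k\ell}=\lambda^{k\ell}\ge64q^2\ell^2>k\ell=|A| .\qedhere
\]
\end{proof}

\paragraph{Block width.}
A \emph{labelling} consists of a set $Y_j\subseteq X_j$ and a map $Q_j\colon Y_j\to2^{[n]}$ for each party $j$. We call $Q_j(x_j)$ the \emph{list} of $x_j$. The labelling \emph{covers} a sum shape $T$ if
\[
\bigcup_{j\in[\ell]}Q_j(x_j)\times\{j\}\quad\text{is heavy under $x$ for every }x\in T\cap(Y_1\times\dots\times Y_\ell).
\]
Fix a labelling that covers $T$, and a party $j$. Write $Y_{-j}=\prod_{i\ne j}Y_i$. For $y\in Y_{-j}$ and $Q\subseteq[n]$, let
\[
P(y,Q)=(Q\times\{j\})\cup\bigcup_{i\ne j}Q_i(y_i)\times\{i\}.
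\]
We say that $Q$ \emph{suffices} for $x_j\in Y_j$ if $P(y,Q)$ is heavy under $(x_j,y)$ for every $y\in Y_{-j}$ with $(x_j,y)\in T$. The current list of $x_j$ suffices, because the labelling covers $T$. The \emph{block width} $\bw(x_j)$ is the least size of a set that suffices for $x_j$.

Now let $\Pi$ be a sum-DAG solving $\Search_{\Ram(n,k)}$. Algorithm~\ref{alg:delete} works through $\Pi$ from the leaves to the root. It gives each surviving input a short list at each node, and deletes the input when this is impossible. We will show that each node deletes few inputs, and that some party loses most of its inputs.

\begin{algorithm2e}[t]
\KwIn{a sum-DAG $\Pi$ solving $\Search_{\Ram(n,k)}$}
Set $Y_j:=X_j$ for all $j\in[\ell]$\;
\ForEach{node $u$ of $\Pi$, with children visited before parents}{
  \eIf{$u$ is a leaf whose clause belongs to the $k$-set $S$}{
    Set $Q^u_j(x_j):=S$ for all $j$ and all $x_j\in Y_j$\;
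  }{
    Set $Q^u_j(x_j):=\bigcup_{v\text{ child of }u}Q^v_j(x_j)$ for all $j$ and all $x_j\in Y_j$\;
  }
  \For{$j=1,\dots,\ell$}{
    \tcc{with respect to $T_u$ and the current labelling $(Y_i,Q^u_i)_{i\in[\ell]}$}
    For each $x_j\in Y_j$, replace $Q^u_j(x_j)$ by a smallest set that suffices for $x_j$\;
    Delete from $Y_j$ every $x_j$ with $|Q^u_j(x_j)|>q$\;
  }
}
\caption{Deleting the inputs of large block width}
\label{alg:delete}
\end{algorithm2e}

\begin{claim}\label{claim:invariant}
Throughout the inner loop at a node $u$, the labelling $(Y_j,Q^u_j)_j$ covers $T_u$ and its lists have size at most $2q$. From the end of that loop onwards, it covers $T_u$ and its lists have size at most $q$.
\end{claim}

\begin{proof}
We use induction along the order in which the nodes are visited. At a leaf, the initial lists have size $k\le q$, and they cover $T_u$ by Claim~\ref{claim:clique-heavy}. At an inner node, the initial lists have size at most $2q$. Every $x\in T_u$ lies in the shape of some child, and supersets of heavy sets are heavy, so these lists cover $T_u$.

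Replacing the lists of one party by sets that suffice preserves the covering property, by definition, and does not increase their sizes. Deleting inputs also preserves it. After round $j$, all remaining lists of party $j$ have size at most $q$.
\end{proof}

The heart of the proof is a tail bound on block width.

\begin{lemma}\label{lem:main}
Let a labelling cover a sum shape $T$, and suppose that all its lists have size at most $2q$. Then for every party $j$ and every integer $s$ with $1\le s\le q+1$,
\[
\bigl|\{x_j\in Y_j\mid\bw(x_j)\ge s\}\bigr|\le4^{-s}\,|X_j| .
\]
\end{lemma}

We first use the lemma to finish the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
Run Algorithm~\ref{alg:delete}. By Claim~\ref{claim:invariant}, Lemma~\ref{lem:main} applies in every round of the inner loop. Taking $s=q+1$, we see that each node deletes at most a $4^{-q-1}$ fraction of each $X_j$.

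The root $r$ is visited last. Taking $s=1$ in its $j$th round, we see that at most $|X_j|/4$ inputs of party $j$ are left with a nonempty list at $r$. Later rounds change neither $Y_j$ nor $Q^r_j$.

Suppose that $|Y_j|>|X_j|/4$ for every $j$ when the algorithm ends. Then each party has a surviving input $x_j$ with $Q^r_j(x_j)=\emptyset$. The colouring $x=(x_1,\dots,x_\ell)$ lies in $T_r$, so by Claim~\ref{claim:invariant} the empty set is heavy under $x$. This is a contradiction.

Hence some party loses at least $3/4$ of its inputs, and $\Pi$ has at least $\frac34\cdot4^{q+1}\ge4^q$ nodes.
\end{proof}

It remains to prove Lemma~\ref{lem:main}. We first examine what happens when one party adds pins to a light set. The lemma below says that making the set heavy requires new patterns of total weight at least $1$, and that the expected weight of the new patterns is small.

\begin{lemma}\label{lem:growth}
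Let $P$ be a set of at most $2q\ell$ pins, let $j\in[\ell]$, and put $Q=\{v\mid(v,j)\in P\}$. Fix inputs $y$ for the parties other than $j$, and a colouring $\alpha$ of $E_j[Q]$. These determine the colours of $E(P)$, and we assume that $P$ is light under them.

Let $\calA$ be the set of patterns $A\subseteq P\cup([n]\times\{j\})$ with $A\not\subseteq P$. For $A\in\calA$, let $N(A)=\{v\notin Q\mid(v,j)\in A\}$, which is nonempty. Then the following hold.
\begin{enumerate}
\item If $x_j\in X_j$ extends $\alpha$, and $P\cup(Q'\times\{j\})$ is heavy under $x=(x_j,y)$ for some $Q'\subseteq[n]$, then $\sum_{A\in\calA}w_x(A)\ge1$.
\item If $\bm x_j\in X_j$ is a uniformly random extension of $\alpha$ and $\bm x=(\bm x_j,y)$, then
\[
\sum_{A\in\calA}4^{|N(A)|}\,\Exp[w_{\bm x}(A)]\le1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, take $Z\subseteq P\cup(Q'\times\{j\})$ with $W_x(Z)>|Z|$, and put $Z_0=Z\cap P$. Since $P$ is light, $W_x(Z_0)\le|Z_0|$. In particular $Z\ne Z_0$. Every pattern that is contained in $Z$ but not in $Z_0$ belongs to $\calA$. Therefore
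\[
\sum_{A\in\calA}w_x(A)\ge W_x(Z)-W_x(Z_0)>|Z|-|Z_0|\ge1 .
\]

For the second item, we compare each $A\in\calA$ with a pattern $A^\circ\subseteq P$. To obtain $A^\circ$, first remove the pins $(v,j)$ with $v\in N(A)$. If some $v\in N(A)$ is left with exactly one pin, remove that pin as well, and call it \emph{stranded}. The result is a pattern, possibly empty, and $|A|\ge|A^\circ|+|N(A)|$.

Let $D$ be the set of edges in $E(A)\cap E_j$ with an endpoint in $N(A)$. We claim that
\begin{equation}\label{eq:rank}
\rk(A)\le\rk(A^\circ)+|D| .
\end{equation}
Take a map $p$ that attains $\rk(A^\circ)$, and reset $p(v):=i$ for every stranded pin $(v,i)$. Such a vertex $v$ does not occur in $A^\circ$, so the number of $p$-foreign edges in $E(A^\circ)$ does not change. Now consider an edge $e\in E(A)\smallsetminus E(A^\circ)$, and let $i=\pi(e)$. For some endpoint $v$ of $e$, the pin $(v,i)$ was removed. If $i=j$, then $e\in D$. Otherwise that pin is stranded, so $p(v)=i$ and $e$ is not $p$-foreign. This proves \eqref{eq:rank}.

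The edges of $D$ lie in $E_j\smallsetminus E_j[Q]$, so their colours under $\bm x$ are uniform and independent. The colours of $E(A^\circ)\subseteq E(P)$ are fixed, and we write $w(A^\circ)$ for the resulting weight. For all of $E(A)$ to have colour $\gamma$, both $E(A^\circ)$ and $D$ must have colour $\gamma$. The latter has probability $2^{-|D|}$. Together with \eqref{eq:rank}, this gives
\begin{equation}\label{eq:expected-weight}
\Exp[w_{\bm x}(A)]\le w(A^\circ)\,\lambda^{-|N(A)|}.
\end{equation}

Next we count the patterns $A$ that give the same $A^\circ$. Since $A$ is a pattern, each $v\in N(A)$ has a pin $(v,i)\in A$ with $i\ne j$, and this pin lies in $P$. Choose one such pin for each $v\in N(A)$, and let $B\subseteq P$ be the set of chosen pins. Every stranded pin is in $B$, so
\[
A=A^\circ\cup B\cup(N(A)\times\{j\}).
\]
As $N(A)$ is the set of vertices occurring in $B$, the pair $(A^\circ,B)$ determines $A$. Put $M=2q\ell$. For a given $A^\circ$, there are thus at most $M^t$ patterns $A\in\calA$ with $|N(A)|=t$.

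Since $P$ is light, the patterns contained in $P$, including the empty one, have total weight at most $M+2\le2M$. Recall that $\lambda\ge16M^2$, so in particular $4M/\lambda\le1/2$. By \eqref{eq:expected-weight},
\[
\sum_{A\in\calA}4^{|N(A)|}\,\Exp[w_{\bm x}(A)]
\le2M\sum_{t\ge1}\Bigl(\frac{4M}{\lambda}\Bigr)^t
\le\frac{16M^2}{\lambda}\le1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $T$ be defined by $\sum_ia_i(x_i)<b$. Put $\mathcal B=\{x_j\in Y_j\mid\bw(x_j)\ge s\}$, and let $\bm x_j$ be uniform in $X_j$. We prove that for every $Q\subseteq[n]$ and every colouring $\alpha$ of $E_j[Q]$,
\begin{equation}\label{eq:induction}
\Pr[\bm x_j\in\mathcal B\mid\bm x_j\text{ extends }\alpha]\le4^{|Q|-s}.
\end{equation}
The lemma is the case $Q=\emptyset$. We use downward induction on $|Q|$. The bound is trivial if $|Q|\ge s$, so assume that $|Q|<s$, and hence $|Q|\le q$. We may also assume that some element of $\mathcal B$ extends $\alpha$.

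For $y\in Y_{-j}$, the colours of $E(P(y,Q))$ are determined by $\alpha$ and $y$. Let $\mathcal Y$ be the set of $y\in Y_{-j}$ for which $P(y,Q)$ is light under these colours. If $x_j\in\mathcal B$ extends $\alpha$, then $Q$ does not suffice for $x_j$, because $|Q|<s$. This means that
\begin{equation}\label{eq:witness}
(x_j,y)\in T\quad\text{for some }y\in\mathcal Y .
\end{equation}
In particular, $\mathcal Y$ is nonempty. Choose $y^*\in\mathcal Y$ to minimize $\sum_{i\ne j}a_i(y^*_i)$. This choice does not depend on $x_j$. By \eqref{eq:witness} and the form of $T$, we have $(x_j,y^*)\in T$ for every $x_j\in\mathcal B$ that extends $\alpha$.

The set $P=P(y^*,Q)$ is light and has at most $2q(\ell-1)+q\le2q\ell$ pins. We may therefore apply Lemma~\ref{lem:growth} to $P$, $y^*$ and $\alpha$. Let $\calA$ and $N(A)$ be as in that lemma.

Suppose that $x_j\in\mathcal B$ extends $\alpha$. The labelling covers $T$, so $P(y^*,Q_j(x_j))$ is heavy under $(x_j,y^*)$, and so is its superset $P\cup(Q_j(x_j)\times\{j\})$. By the first item of Lemma~\ref{lem:growth}, the patterns in $\calA$ have total weight at least $1$ under $(x_j,y^*)$.

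From now on, condition on $\bm x_j$ extending $\alpha$, and write $\bm x=(\bm x_j,y^*)$. We have just shown that
\[
\Pr[\bm x_j\in\mathcal B]\le\sum_{A\in\calA}\Exp\bigl[w_{\bm x}(A)\cdot\mathbf 1[\bm x_j\in\mathcal B]\bigr].
\]
The weight $w_{\bm x}(A)$ depends on $\bm x_j$ only through the colours of $E_j[Q\cup N(A)]$. The set $Q\cup N(A)$ is strictly larger than $Q$. By the induction hypothesis, conditioned on any values of these colours, the event $\bm x_j\in\mathcal B$ has probability at most $4^{|Q|+|N(A)|-s}$. Hence
\[
\Pr[\bm x_j\in\mathcal B]\le4^{|Q|-s}\sum_{A\in\calA}4^{|N(A)|}\,\Exp[w_{\bm x}(A)]\le4^{|Q|-s},
\]
where the last step is the second item of Lemma~\ref{lem:growth}. This proves \eqref{eq:induction}.
\end{proof}

\section{Upper Bound for Few Parties}

We close by showing that the number of parties in Theorem~\ref{thm:dag} has to grow with $n^{1/k}$.

\begin{theorem}\label{thm:few}
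Let $h\ge1$ and $n\ge R_{2h}(k)$, and let $m$ be the number of clauses of $\Ram(n,k)$. For every $h$-partition there is a sum-DAG of size at most $2m$ solving $\Search_{\Ram(n,k)}$.
\end{theorem}

Since $R_4(k)\le256^k$, the case $h=2$ gives Theorem~\ref{thm:informal-two}. It also shows that a superpolynomial two-party lower bound for $\Ram(4^k,k)$ would prove $R_4(k)>4^k$. Fixing some variables beforehand does not help, because the fixed variables can be handed to either party.

\begin{proof}
Suppose that each party $j$ has an input $x_j$ under which no $k$-clique with all its edges in $E_j$ is monochromatic. Colour each edge $e\in E_j$ by the pair consisting of $j$ and the colour of $e$ under $x_j$. This uses $2h$ colours and creates no monochromatic $k$-clique, contrary to $n\ge R_{2h}(k)$.

So there is a party $j$ such that the clauses $C_1,\dots,C_t$ with all their variables in $E_j$ are already unsatisfiable. For $i\in[t]$, let $L_i$ be the set of colourings that falsify $C_i$, and let $T_i=L_1\cup\dots\cup L_i$. Membership in any of these sets depends only on $x_j$. Each of them is therefore a sum shape: take $a_j$ to be minus its indicator function, and let the other functions and $b$ be zero.

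Make the $L_i$ the leaves, identify $T_1$ with $L_1$, and give $T_i$ the children $T_{i-1}$ and $L_i$ for $i\ge2$. The root $T_t$ contains every colouring. This sum-DAG has at most $2t\le2m$ nodes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW25}
P.~Beame and M.~Whitmeyer.
Multiparty communication complexity of collision-finding and cutting planes proofs of concise pigeonhole principles.
In \emph{ICALP}, 2025.

\bibitem{CGMS23}
M.~Campos, S.~Griffiths, R.~Morris, and J.~Sahasrabudhe.
An exponential improvement for diagonal Ramsey.
arXiv:2303.09521, 2023.

\bibitem{CCT87}
W.~Cook, C.~R. Coullard, and G.~Tur\'an.
On the complexity of cutting-plane proofs.
\emph{Discrete Applied Mathematics}, 18, 1987.

\bibitem{dREGJR26}
S.~F. de~Rezende, D.~Engstr\"om, Y.~Ghannane, D.~A. Janett, and A.~Riazanov.
Average-case hardness of binary-encoded clique in proof and communication complexity.
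arXiv:2605.10941, 2026.

\bibitem{Erd47}
P.~Erd\H{o}s.
Some remarks on the theory of graphs.
\emph{Bulletin of the AMS}, 53, 1947.

\bibitem{ES73}
P.~Erd\H{o}s and J.~L. Selfridge.
On a combinatorial game.
\emph{Journal of Combinatorial Theory, Series A}, 14, 1973.

\bibitem{ES35}
P.~Erd\H{o}s and G.~Szekeres.
A combinatorial problem in geometry.
\emph{Compositio Mathematica}, 2, 1935.

\bibitem{FPPR22}
N.~Fleming, D.~Pankratov, T.~Pitassi, and R.~Robere.
Random $\Theta(\log n)$-CNFs are hard for cutting planes.
\emph{Journal of the ACM}, 69, 2022.

\bibitem{GGKS20}
A.~Garg, M.~G\"o\"os, P.~Kamath, and D.~Sokolov.
Monotone circuit lower bounds from resolution.
\emph{Theory of Computing}, 16, 2020.

\bibitem{GRS90}
R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer.
\emph{Ramsey Theory}.
Wiley, second edition, 1990.

\bibitem{Hak85}
A.~Haken.
The intractability of resolution.
\emph{Theoretical Computer Science}, 39, 1985.

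\bibitem{HC99}
A.~Haken and S.~A. Cook.
An exponential lower bound for the size of monotone real circuits.
\emph{Journal of Computer and System Sciences}, 58, 1999.

\bibitem{HP17}
P.~Hrube\v{s} and P.~Pudl\'ak.
Random formulas, monotone circuits, and interpolation.
In \emph{FOCS}, 2017.

\bibitem{Kra11}
J.~Kraj\'i\v{c}ek.
A note on propositional proof complexity of some Ramsey-type statements.
\emph{Archive for Mathematical Logic}, 50, 2011.

\bibitem{KM81}
B.~Krishnamurthy and R.~N. Moll.
Examples of hard tautologies in the propositional calculus.
In \emph{STOC}, 1981.

\bibitem{Lau16}
M.~Lauria.
A rank lower bound for cutting planes proofs of Ramsey's theorem.
\emph{ACM Transactions on Computation Theory}, 8, 2016.

\bibitem{LPRT17}
M.~Lauria, P.~Pudl\'ak, V.~R\"odl, and N.~Thapen.
The complexity of proving that a graph is Ramsey.
\emph{Combinatorica}, 37, 2017.

\bibitem{Pud91}
P.~Pudl\'ak.
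Ramsey's theorem in bounded arithmetic.
In \emph{Computer Science Logic 1990}, Springer, 1991.

\bibitem{Pud97}
P.~Pudl\'ak.
Lower bounds for resolution and cutting plane proofs and monotone computations.
\emph{Journal of Symbolic Logic}, 62, 1997.

\bibitem{Pud12}
P.~Pudl\'ak.
A lower bound on the size of resolution proofs of the Ramsey theorem.
\emph{Information Processing Letters}, 112, 2012.

\bibitem{Sok17}
D.~Sokolov.
Dag-like communication and its applications.
In \emph{CSR}, 2017.

\bibitem{Sok24}
D.~Sokolov.
Random $(\log n)$-CNF are hard for cutting planes (again).
In \emph{STOC}, 2024.

\end{thebibliography}

\end{document}
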